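\documentclass{article}

\usepackage{a4wide,amsmath,amssymb}

\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}_4}
\newcommand{\RZ}{\mathbb{R}/\mathbb{Z}}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\Tr}{Tr}
\newenvironment{statement}[1]
  {\par\vspace{3mm}\noindent\textbf{#1}\quad\slshape}{\par\vspace{3mm}}

\title{\textbf{Constant versus Linear Communication\\
with Multiparty Entanglement}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider $k$ parties who each hold an $n$-bit input and who broadcast
classical bits in order to evaluate a Boolean function. Buhrman, van Dam,
H{\o}yer, and Tapp found a function for which prior entanglement lowers the
cost from about $k\log_2k$ bits to $k$ bits. Exponential savings have been
found since, but it has remained open whether a constant number of bits with
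entanglement can replace an unbounded number without it.

For every $k\ge4$ we construct a promise function $F$ whose exact
communication complexity with entanglement is $k$, and which requires
$\Omega(kn)$ bits without entanglement, even when shared randomness, bounded
error, and any number of rounds are allowed. Since $kn$ bits suffice for
every function, the lower bound is optimal up to a constant factor. We then
extend $F$ to a total function $G$ that gives the same separation when both
sides may err with probability $1/3$.

In particular, there are four-player XOR games with entangled bias $1$ and
classical bias $2^{-\Omega(n)}$. This answers a question of Bannink, Bri\"et,
Buhrman, Labib, and Lee with the smallest possible number of players.
\end{abstract}


\section{Introduction}

Entangled particles carry no messages, yet parties who share them may need
fewer messages to evaluate a function of their joint data. Cleve and
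Buhrman~\cite{CB97} gave the first example. In this article we determine, up
to a constant factor, how large the saving can be for four or more parties.

Let $f$ be a Boolean function of $k$ strings of $n$ bits each, and let party
$P_i$ hold the $i$-th string. The function may come with a promise, in which
case it is defined only on certain {\em valid\/} inputs. Otherwise it is
{\em total}. The parties broadcast classical bits, the bits sent so far
determine who speaks next, and in the end everyone must output the value
of~$f$. We write $C(f,k,n)$ for the worst-case number of bits used by the best
errorless protocol, and $Q(f,k,n)$ for the same number when the parties share
an entangled state that is independent of their inputs. If shared randomness
and error probability $1/3$ are allowed, we write $C_{1/3}$ and $Q_{1/3}$. All
four quantities are at most $(k-1)n+1$.

Buhrman, van Dam, H{\o}yer, and Tapp~\cite{BDHT99} exhibited a promise function
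with $Q=k$ and $C\approx k\log_2k$ for $n\ge\log_2k$. In their protocol each
party broadcasts one bit, and the answer is the parity of these bits. The gap
grows with the number of parties, but longer inputs do not widen it, because
$O(k\log k)$ classical bits suffice for their function whatever $n$ is.

Gaps that grow with $n$ were found for two parties~\cite{BCW98,Raz99}. For
bounded-error classical protocols they now stand at $O(\log n)$ against
$\Omega(n^{1-\varepsilon})$ for promise functions~\cite{BS21,SSW21}, even with
an exact quantum protocol~\cite{Ye26}. For total functions,
Gavinsky~\cite{Gav26} recently proved an exponential separation, which
Le~Gall~\cite{LG26} sharpened to $\mathrm{polylog}(n)$ against
$\Omega(n^{1-\varepsilon})$. Exponential separations are also known in several
multiparty models~\cite{CBW26,WWY26}. With two parties one cannot do better
than exponential, since $C_{1/3}\le2^{O(Q_{1/3})}$ for every Boolean
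function~\cite{SZ08,LS09}. (Relations behave differently. There, entanglement
can remove a linear amount of communication altogether~\cite{HLM25}.)

This leaves the following question. Is there, for some fixed $k$, a family of
Boolean functions whose complexity is bounded with entanglement while
$C_{1/3}$ is unbounded? Bannink {\em et~al.}~\cite{BBBLL19} state it as an open
problem and relate it to {\em XOR games}. In such a game each party outputs one
bit without communicating, the parity of the bits should equal $f$, and the
{\em bias\/} is the probability of success minus that of failure under a given
input distribution. Their Question~1.1 asks for XOR games with a fixed number
of players, entangled bias $1$, and classical bias tending to~$0$.

Several results come close. The ratio of the two biases is unbounded for three
players~\cite{PWPVJ08,BV13}, but in those games the entangled bias also tends
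to zero, and Bri\"et and Vidick~\cite{BV13} asked whether this can be avoided.
Cat states and EPR pairs cannot help, as they give only a bounded
ratio~\cite{PWPVJ08,BBLV13}. There are XOR games that have a perfect quantum
strategy but none that consists of phase rotations on a cat state, as
in~\cite{BDHT99}. Bene Watts {\em et~al.}~\cite{WHKN19} gave one with six
players, and Tang {\em et~al.}~\cite{TZBWC26} one with four players in the
commuting-operator model. These are single games, with a constant classical
bias. For three players, Bene Watts and Helton~\cite[Theorem~2.8]{WH23} proved
that an XOR game with entangled bias $1$ can always be won classically with
probability at least $0.57$.

We first treat four parties. We construct an XOR game with $O(d)$-bit
questions, a perfect entangled strategy, and classical bias $2^{-\Omega(d)}$.
Together with~\cite{WH23}, this shows that the answer to Question~1.1
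of~\cite{BBBLL19} is yes precisely when there are at least four players.

We then allow any number $k\ge4$ of parties, and obtain a promise function $F$
and a total function $G$ with
\[
Q(F,k,n)=k,\qquad Q_{1/3}(G,k,n)\le k,\qquad
C_{1/3}(F,k,n),\ C_{1/3}(G,k,n)=\Theta(kn).
\]
The entangled protocol still has one bit per party, as in~\cite{BDHT99}, but
the classical cost is now a constant fraction of the entire input. For $k=4$
the separation is $4$ bits against $\Omega(n)$. For fixed $k$, the linear lower
bound holds even for parties who exchange qubits and share EPR pairs.

The construction depends on five matrices over the field with four elements. We
prove that almost every choice of them works, but we do not name a specific
one. The lower bound uses the polynomial Freiman--Ruzsa theorem of Gowers,
Green, Manners, and Tao~\cite{GGMT24}, and we do not compute its constant. We do
not know whether three parties admit an unbounded separation by means of
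protocols that err, or that are not of the parity form.


\section{The Four-Point Problem}\label{sec:four}

Throughout this section there are four parties. Their inputs are the four
points $x$, $y$, $x+y$, and $x+Ty$ of a finite Abelian group $U$, where $T$ is
an automorphism of~$U$. We first describe $U$ and $T$, and then the function.

Write $e(\theta)=\exp(2\pi\sqrt{-1}\,\theta)$. A {\em form\/} on an Abelian
group is a map of two arguments into $\RZ$ that is additive in each argument. A
form $\omega$ is {\em alternating\/} if $\omega(u,u)=0$ for all $u$, which
implies $\omega(u,v)=-\omega(v,u)$. A matrix is alternating if it is
skew-symmetric and has zero diagonal.

Let $t=X^2+X+1$, let $I$ be the ideal $(2,t)$ of $\Z[X]$, and set
\[
R=\Z[X]/I^5 .
\]
The polynomials $t^i$ and $Xt^i$ ($i\ge0$) are a basis of $\Z[X]$ over $\Z$,
and $I^s=\bigoplus_{i\ge0}2^{\max(s-i,0)}\,t^i(\Z+\Z X)$. It follows that
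$|R|=2^{30}$ and $32R=0$. The ring $R$ is local, with residue field
$\Z[X]/I=\F$, and a bar will denote reduction modulo~$I$. The elements $X$ and
$X-1$ are units of $R$, since they are nonzero in~$\F$. The ideal $I^4/I^5$ of
$R$ is a vector space over $\F$ with basis
\[
\mu_j=2^{\,j-1}\,t^{\,5-j}\qquad(1\le j\le5).
\]
For $v\in R^d$ the product $\mu_jv$ depends only on $q=\bar v\in\F^d$, and we
also denote it by $\mu_jq$.

Fix alternating $d\times d$ matrices $A_1,\dots,A_5$ over $\F$, and define the
$R$-modules
\begin{equation}\label{eq:module}
N=\Big\{\sum_{j=1}^5\mu_jq_j\ :\ q_j\in\F^d,\ \sum_{j=1}^5A_jq_j=0\Big\},
\qquad U=R^d/N .
\end{equation}
Let $T$ be multiplication by $X$ on~$U$. Then $|U|$ is a power of two not
exceeding $2^{30d}$, we have $32U=0$, both $T$ and $T-1$ are automorphisms, and
$(T^2+T+1)^5=0$.

The matrices also give an alternating form on~$U$. Fix a nonzero additive map
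$\lambda:\F\to\RZ$. As $\RZ$ is divisible, the map
$\sum_i\mu_ia_i\mapsto\lambda(a_j)$ extends from $I^4/I^5$ to an additive map
$\lambda_j:R\to\RZ$. Lift each $A_j$ to an alternating matrix $\tilde A_j$ over
$R$, and for $u,v\in R^d$ put
$\omega(u,v)=\sum_j\lambda_j(u^\top\tilde A_jv)$. Then
\begin{equation}\label{eq:omega}
\omega(u,u)=\omega(u,Xu)=0
\qquad\text{and}\qquad
\omega(u,\mu_jq)=\lambda(\bar u^\top A_jq).
\end{equation}
The last identity shows that $\omega$ vanishes when one argument lies in~$N$.
We may therefore regard it as a form on~$U$.

By Eq.~\ref{eq:omega}, both $\omega(u,v)$ and $\omega(u,Tv)$ are alternating
forms on~$U$. Choose forms $\alpha$ and $\beta$ on $U$ with
\begin{equation}\label{eq:split}
\alpha(u,v)-\alpha(v,u)=-\omega(u,Tv),\qquad
\beta(u,v)-\beta(v,u)=\omega(u,v).
\end{equation}
To obtain $\beta$, write $U$ as a direct sum of cyclic groups with generators
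$u_1,u_2,\dots$, and let $\beta(u_i,u_j)$ be $\omega(u_i,u_j)$ for $i<j$ and
$0$ otherwise. The same recipe gives~$\alpha$. Now set
\[
b(x,y)=\alpha(x,y)+\beta(x,Ty).
\]
By Eq.~\ref{eq:split}, we also have $b(x,y)=\alpha(y,x)+\beta(Ty,x)$.

We call an input $\mathbf x=(x_1,x_2,x_3,x_4)\in U^4$ {\em valid\/} if, for some
$x,y\in U$, it equals
\begin{equation}\label{eq:promise}
L(x,y)=(x,\ y,\ x+y,\ x+Ty).
\end{equation}
To the four parties we assign the forms
\[
\phi_1=-\alpha-\beta,\qquad
\phi_2(y,v)=-\alpha(y,v)-\beta(Ty,Tv),\qquad
\phi_3=\alpha,\qquad \phi_4=\beta .
\]
For $\mathbf x=L(x,y)$ and $\mathbf w=L(u,v)$, expanding $\phi_3$ and $\phi_4$
gives
\begin{equation}\label{eq:local}
\sum_{i=1}^4\phi_i(x_i,w_i)
=\alpha(x,v)+\beta(x,Tv)+\alpha(y,u)+\beta(Ty,u)
=b(x,v)+b(u,y).
\end{equation}
For each $i$ and each $w\in U$, pick $\theta_i(w)\in\RZ$ with
$2\theta_i(w)=\phi_i(w,w)$. Taking $\mathbf w=\mathbf x$ in Eq.~\ref{eq:local}
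shows that $b(x,y)-\sum_i\theta_i(x_i)$ is either $0$ or $1/2$. The
{\em Four-Point Problem\/} is to decide which, that is, to compute the Boolean
function $f$ defined on valid inputs by
\begin{equation}\label{eq:f}
(-1)^{f(\mathbf x)}=e\Big(b(x,y)-\sum_{i=1}^4\theta_i(x_i)\Big),
\qquad \mathbf x=L(x,y).
\end{equation}

\begin{statement}{Theorem 1}
With a shared state of at most $30d+1$ qubits per party, and without
communicating, the four parties can each output a bit so that the parity of the
four bits equals $f(\mathbf x)$ with certainty if $\mathbf x$ is valid, and is
uniformly random if $\mathbf x$ is not valid.
\end{statement}

Without entanglement, the parties can do almost no better than guessing.

\begin{statement}{Theorem 2}
There is a constant $c>0$ such that, for all sufficiently large $d$ and for all
but a $2^{-\Omega(d^2)}$ fraction of the choices of $A_1,\dots,A_5$, the
following holds. If $g_1,\dots,g_4:U\to\mathbb C$ are bounded by $1$ in
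absolute value, and $\mathbf x$ is a uniformly random valid input, then
\[
\Big|\E_{\mathbf x}\,(-1)^{f(\mathbf x)}\,
g_1(x_1)\,g_2(x_2)\,g_3(x_3)\,g_4(x_4)\Big|\le2^{-cd}.
\]
\end{statement}

The XOR game for $f$ thus has entangled bias $1$ and classical bias at most
$2^{-cd}$.

\subsection{Quantum Upper Bound}

The protocol of~\cite{BDHT99} has each party apply a phase to her qubit of a
cat state. We keep that protocol, but replace the phase by a controlled unitary
on a second shared state. The value of $f$ is an eigenvalue, which is passed to
the cat state by the usual phase kickback~\cite{CEMM98}.

Besides the cat state $(\ket{0000}+\ket{1111})/\sqrt2$, the parties share
\[
\ket\psi=\frac1{|U|}\sum_{u,v\in U}e\big(-b(u,v)\big)\,
\ket u\ket v\ket{u+v}\ket{u+Tv},
\]
where $P_i$ holds the $i$-th register. On input $x_i$, party $P_i$ uses the
unitary operator
\[
D_i:\ \ket w\longmapsto e\big(-\theta_i(x_i)-\phi_i(x_i,w)\big)\,\ket{w+x_i}.
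\]
Let $D=D_1\otimes D_2\otimes D_3\otimes D_4$. Suppose that $\mathbf x=L(x,y)$.
By Eq.~\ref{eq:local}, the amplitude of $\ket{L(u+x,v+y)}$ in $D\ket\psi$ is
$1/|U|$ times
\[
e\Big(-b(u,v)-b(x,v)-b(u,y)-\sum_i\theta_i(x_i)\Big)
=(-1)^{f(\mathbf x)}\,e\big(-b(u+x,v+y)\big).
\]
Hence $D\ket\psi=(-1)^{f(\mathbf x)}\ket\psi$. Suppose instead that $\mathbf x$
is not valid. The valid inputs form a subgroup of $U^4$, which supports
$\ket\psi$, and $D\ket\psi$ is supported on a different coset of it. Hence
$\langle\psi|D|\psi\rangle=0$.

Each party applies $D_i$, controlled on her qubit of the cat state. This
produces
\[
\big(\ket{0000}\otimes\ket\psi+\ket{1111}\otimes D\ket\psi\big)/\sqrt2 .
\]
She then applies a Hadamard transform to that qubit, measures it, and outputs
the result~$o_i$. The expectation of $(-1)^{o_1+o_2+o_3+o_4}$ is the
expectation, in the displayed state, of the operator that flips all four
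qubits. This equals the real part of $\langle\psi|D|\psi\rangle$, and Theorem~1
follows.

\subsection{Classical Lower Bound}

Call a form $\gamma$ on a submodule $V\subseteq U$ a {\em balanced splitting\/}
if, for all $u,v\in V$,
\[
\gamma(u,v)-\gamma(v,u)=\omega(u,v)
\qquad\text{and}\qquad
\gamma(Tu,v)=\gamma(u,Tv).
\]
The quantum protocol needed only the first of these two properties for~$\beta$.
We show that a good classical strategy yields a form with both properties on a
large submodule, and that for most matrices there is no such form.

It is a known phenomenon in commutative algebra that the natural map
$\Lambda^2U\to U\otimes_RU$ can fail to be injective, so that a balanced
splitting need not exist on all of~$U$. Our first lemma says that for our
modules the failure persists on every large submodule. Let
$r=\lfloor d/30\rfloor$.

\begin{statement}{Lemma 1}
Let $A_1,\dots,A_5$ be independent, uniformly random alternating matrices. The
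probability that some submodule of $U$ of index at most $4^r$ has a balanced
splitting is at most $4^{-d^2/20+5d/2}$.
\end{statement}

The second lemma holds for arbitrary forms $b$. It is proved in the appendix.

\begin{statement}{Lemma 2}
There is a constant $K\ge1$ with the following property. Let $U$ be a finite
Abelian group with $32U=0$, let $T$ and $T-1$ be automorphisms of $U$, let $b$
be a form on $U$, and let $0<\delta\le1/2$. Suppose that
\begin{equation}\label{eq:corr}
\Big|\E_{x,y\in U}e\big(b(x,y)\big)\,
g_1(x)\,g_2(y)\,g_3(x+y)\,g_4(x+Ty)\Big|\ge\delta
\end{equation}
for some complex functions $g_i$ bounded by~$1$. Then there are a subgroup
$U'\subseteq U$ of index at most $\delta^{-K}$ and a symmetric form $\sigma$ on
$U'$ such that
\begin{equation}\label{eq:sym}
b(u,v)+\sigma(u,Tv)=b(v,u)+\sigma(v,Tu)
\qquad\text{whenever }u,v,Tu,Tv\in U'.
\end{equation}
\end{statement}

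We first deduce Theorem~2. Take matrices outside the exceptional event of
Lemma~1. Put $\delta=4^{-r/(10K)}$, and let $d$ be large enough that
$\delta\le1/2$. Assume that the average in Theorem~2 has absolute value at
least~$\delta$. Absorbing the phases $e(-\theta_i)$ of Eq.~\ref{eq:f} into the
$g_i$ gives Eq.~\ref{eq:corr}, so Lemma~2 provides $U'$ and~$\sigma$. Let
\[
V=\bigcap_{j=0}^{9}T^{-j}U'.
\]
Since $T$ satisfies a monic integer polynomial of degree $10$, we have
$TV\subseteq V$. Thus $V$ is a submodule, and its index is at most
$\delta^{-10K}=4^r$.

Let $\gamma=\beta+\sigma$ on~$V$. As $\sigma$ is symmetric,
$\gamma(u,v)-\gamma(v,u)=\omega(u,v)$. Equation~\ref{eq:sym} reads
$\alpha(u,v)+\gamma(u,Tv)=\alpha(v,u)+\gamma(v,Tu)$, and so, by
Eq.~\ref{eq:split},
\[
\gamma(v,Tu)=\gamma(u,Tv)-\omega(u,Tv)=\gamma(Tv,u).
\]
So $\gamma$ is a balanced splitting on $V$, contrary to our choice of the
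matrices. The average is therefore smaller than $\delta$ in absolute value. As
$r\ge d/60$ for $d\ge30$, Theorem~2 holds with $c=1/(300K)$.

We now prove Lemma~1. For a $d\times d$ matrix $M$ over $\F$, let
\[
\Phi_M(A)=MA+AM^\top+A .
\]
This is a linear map from the space of alternating matrices to itself. We say
that a matrix $B$ {\em vanishes on\/} a subspace $E\subseteq\F^d$ if
$p^\top Bq=0$ for all $p,q\in E$. The proof rests on two claims.
\begin{enumerate}
\item[(i)] If a submodule of index at most $4^r$ has a balanced splitting, then
there are a matrix $M$ and a subspace $E\subseteq\F^d$ of codimension $r$ such
that $\Phi_M(A_1),\dots,\Phi_M(A_5)$ all vanish on~$E$.
\item[(ii)] For every $M$, the map $\Phi_M$ has rank at least $d^2/4-d/2$.
\end{enumerate}

To prove~(i), let $\gamma$ be a balanced splitting on $V$, and let
$\tilde V\subseteq R^d$ be the preimage of~$V$. We view $\gamma$ as a form on
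$\tilde V$ that is zero when an argument lies in~$N$. Since $X$ generates $R$,
we have $\gamma(\rho u,v)=\gamma(u,\rho v)$ for every $\rho\in R$. The image
$E$ of $\tilde V$ in $\F^d$ is a subspace of index at most $4^r$, and so of
codimension at most~$r$.

For $u,v\in\tilde V$, the value $\gamma(u,\mu_jv)=\gamma(\mu_ju,v)$ depends only
on $p=\bar u$ and $q=\bar v$. Call it $\Gamma_j(p,q)$. Then $\Gamma_j$ is a form
on $E$ with $\Gamma_j(ap,q)=\Gamma_j(p,aq)$ for $a\in\F$. Every additive map
$\F\to\RZ$ can be written as $a\mapsto\lambda(aa')$ for exactly one $a'\in\F$.
There is thus a unique map $B_j:E\times E\to\F$ with
\[
\Gamma_j(p,aq)=\lambda\big(aB_j(p,q)\big)\qquad\text{for all }a\in\F,
\]
and by uniqueness it is bilinear over~$\F$. By Eq.~\ref{eq:omega},
\[
\Gamma_j(p,q)-\Gamma_j(q,p)=\gamma(u,\mu_jv)-\gamma(\mu_jv,u)
=\lambda(p^\top A_jq).
\]
Applying this to all scalar multiples of $q$ gives, in characteristic two,
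\begin{equation}\label{eq:B}
B_j(p,q)+B_j(q,p)=p^\top A_jq\qquad(p,q\in E).
\end{equation}

Next suppose that $q_1,\dots,q_5\in E$ satisfy $\sum_jA_jq_j=0$. Then
$\sum_j\mu_jaq_j\in N$ for every $a\in\F$. Hence $\sum_j\Gamma_j(p,aq_j)=0$,
and so $\sum_jB_j(p,q_j)=0$, for all $p\in E$. In other words, the linear map
$(q_j)\mapsto\sum_jB_j(\cdot,q_j)$ from $E^5$ to the dual space $E^*$ factors
through $(q_j)\mapsto\sum_jA_jq_j$. Extend the induced map to a linear map
$\F^d\to E^*$, and lift it along the surjection $\F^d\to E^*$ given by the dot
product. The result is a single matrix $M$ with
\[
B_j(p,q)=p^\top MA_jq\qquad(p,q\in E,\ 1\le j\le5).
\]
Since $A_j^\top=A_j$, Eq.~\ref{eq:B} now says that each $\Phi_M(A_j)$ vanishes
on~$E$. Shrinking $E$ to codimension exactly $r$ gives~(i).

To prove~(ii), we pass to the algebraic closure of $\F$, which does not change
the rank. Choose a basis $v_1,\dots,v_d$ in which $M$ is upper triangular, with
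diagonal entries $\nu_1,\dots,\nu_d$. Write $u\wedge v=uv^\top+vu^\top$. The
matrices $v_i\wedge v_j$ with $i<j$ are a basis of the alternating matrices,
and
\[
\Phi_M(v_i\wedge v_j)=Mv_i\wedge v_j+v_i\wedge Mv_j+v_i\wedge v_j .
\]
If we order this basis by the value of $i+j$, then $\Phi_M$ is triangular with
diagonal entries $\nu_i+\nu_j+1$. Join $i$ and $j$ by an edge when this entry is
zero. The resulting graph has no triangle, because the three equations of a
triangle add up to $1=0$. By Mantel's theorem it has at most $d^2/4$ edges. At
least $\binom d2-d^2/4$ diagonal entries are therefore nonzero, which is~(ii).

It remains to count. Fix $M$ and a subspace $E$ of codimension~$r$. The
alternating matrices that vanish on $E$ form a space of dimension
$\binom d2-\binom{d-r}2\le rd$. By~(ii), the matrices $A$ for which $\Phi_M(A)$
vanishes on $E$ thus form a subspace of codimension at least $d^2/4-d/2-rd$.
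There are $4^{d^2}$ choices of $M$ and at most $4^{rd}$ choices of~$E$. By~(i)
and the independence of the $A_j$, the probability in Lemma~1 is at most
\[
4^{\,d^2+rd-5(d^2/4-d/2-rd)}=4^{-d^2/4+6rd+5d/2}\le4^{-d^2/20+5d/2}.
\]
This proves Lemma~1.


\section{Many Parties and a Total Function}\label{sec:many}

We now turn to $k\ge4$ parties with $n$-bit inputs. Let
$d=\lfloor(n-1)/30\rfloor$ and $m=\lfloor k/4\rfloor$, and fix matrices for
which Theorem~2 holds. Party $P_i$ reads from her input a bit $z_i$ and an
element $x_i\in U$, and ignores any remaining bits. The first $4m$ parties are
divided into $m$ blocks of four, and $\mathbf x^{(j)}\in U^4$ denotes the
elements held in the $j$-th block. An input is {\em valid\/} if every
$\mathbf x^{(j)}$ is valid in the sense of Eq.~\ref{eq:promise}. On valid
inputs, let
\[
F=f(\mathbf x^{(1)})\oplus\dots\oplus f(\mathbf x^{(m)})
\oplus z_1\oplus\dots\oplus z_k .
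\]
Let $G$ be the total function that equals $F$ on valid inputs and $0$ on all
others.

\begin{statement}{Theorem 3}
There are constants $c'>0$ and $n_0$ such that, for all $k\ge4$ and $n\ge n_0$,
\begin{equation}\label{eq:quantum}
Q(F,k,n)=k\qquad\text{and}\qquad Q_{1/3}(G,k,n)\le k,
\end{equation}
whereas
\begin{equation}\label{eq:classical}
c'kn\le C_{1/3}(F,k,n)\le C_{1/3}(G,k,n)\le(k-1)n+1 .
\end{equation}
\end{statement}

\subsection{With Entanglement}

Each block runs the procedure of Theorem~1 on its own copy of the shared
states, so that its members obtain bits~$o_i$. A party outside the blocks sets
$o_i=0$. Every party then broadcasts $o_i\oplus z_i$. On a valid input, the
parity of these $k$ bits is the value of~$F$.

That $k$ bits are needed follows as in~\cite{BDHT99}. Suppose that an exact
protocol, on some valid input, produces with positive probability a transcript
of fewer than $k$ bits. Some party $P_i$ is silent in this transcript. She acts
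only on her own particles, so flipping $z_i$ does not affect the joint
probability of the transcript and the outputs of the others. But flipping $z_i$
preserves validity and changes $F$, so the protocol errs on one of the two
inputs.

For $G$ the parties send the same $k$ bits. If some block is not valid, then
the parity of its bits is uniform and independent of the other blocks, and so
the overall parity is uniform. The overall parity is thus odd with certainty if
$G=1$, and with probability at most $1/2$ if $G=0$. The parties also use a
shared coin that shows heads with probability $2/3$. They output $1$ when the
parity is odd and the coin shows heads. The error probability is at most $1/3$
on every input, and Eq.~\ref{eq:quantum} follows. Alternatively, $s$
repetitions without the coin give one-sided error $2^{-s}$ with $sk$ bits.

\subsection{Without Entanglement}

Only the first inequality of Eq.~\ref{eq:classical} needs proof, and for this
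we use the discrepancy method (see~\cite{KN97}). Let the blocks receive
independent, uniformly random valid inputs, and fix all other input bits to
zero. If $g_1,\dots,g_k$ are functions of the individual inputs, bounded by
$1$, then the expectation of $(-1)^Fg_1\cdots g_k$ factors over the blocks.
Theorem~2 therefore gives
\begin{equation}\label{eq:disc}
\big|\E\,(-1)^F\,g_1\cdots g_k\big|\le2^{-cdm}.
\end{equation}

Consider a protocol that uses at most $\ell$ bits and is correct with
probability at least $1/2+\varepsilon$ on every valid input. We can fix its
random choices so that $P_1$ is still correct with this probability under our
distribution. There are at most $2^\ell$ transcripts. The inputs that lead to a
given transcript form a rectangle $R_1\times\dots\times R_k$, on which the
answer of $P_1$ depends only on her own input. Let $g_i$ be the indicator
function of $R_i$, and change the sign of $g_1$ where $P_1$ answers~$1$. By
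Eq.~\ref{eq:disc}, the transcript contributes at most $2^{-cdm}$ to the bias of
her answer. Summing over transcripts, we get $2\varepsilon\le2^{\ell-cdm}$, that
is,
\[
\ell\ \ge\ c\,\Big\lfloor\frac{n-1}{30}\Big\rfloor\Big\lfloor\frac k4\Big\rfloor
-\log_2\frac1{2\varepsilon}.
\]
With $\varepsilon=1/6$ this completes the proof of Theorem~3. It also shows
that $\Omega(kn)$ bits are needed even for an advantage of $2^{-c''kn}$ over
guessing, where $c''>0$ is a small enough constant.

Finally, quantum channels and pairwise entanglement are no substitute for the
state $\ket\psi$. Suppose that the parties share randomness and any number of
EPR pairs, but no other entanglement, and that they compute $F$ with error
$1/3$ by sending $q$ bits and qubits in total. Teleportation turns this into a
protocol with $2q$ classical bits. A standard argument turns that protocol into
a strategy for the XOR game. The parties guess a common random transcript, and
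each runs her part of the protocol as if the others had followed it. A party
whose own messages disagree with the guess outputs a fresh random bit.
Otherwise $P_1$ outputs her answer and any other party outputs~$0$. The bias of
this strategy is at least $2^{-2q}/3$.

Bri\"et {\em et~al.}~\cite{BBLV13} (Theorem~2 of the arXiv version, with
coalitions of size two) proved that if $s$ pairs of players share maximally
entangled states of any dimension, then the bias of an XOR game is at most
$(\sqrt2\,K_G^{\mathbb C})^s$ times the classical bias. Here
$K_G^{\mathbb C}<1.41$ is the complex Grothendieck constant, so this factor is
at most~$2^s$. Together with Eq.~\ref{eq:disc}, this gives
\[
2q\ \ge\ cdm-\binom k2-\log_23 .
\]
For every fixed $k\ge4$, both $F$ and $G$ thus require $\Omega(n)$ communication
in this model as well.


\section*{Appendix: From a Classical Strategy to a Symmetric Form}

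We prove Lemma~2. The outline is that of the inverse theorem for the Gowers
$U^3$ norm~\cite{Gow98,GT08,Sam07}: find many large Fourier coefficients of
derivatives, place them in a coset of a subgroup, and establish symmetry. We
phrase it in terms of Weyl operators and isotropic subgroups, as is done in
work on testing stabilizer states~\cite{ABD24,BDH24}. Lemmas~3 and~4 below are
versions, for our groups, of steps in those arguments. Additive combinatorics
was used earlier to bound the classical value of a nonlocal game by Braverman,
Khot, and Minzer~\cite{BKM23}.

We use two theorems without proof. An {\em additive quadruple\/} in a set $S$ is
a tuple $(z_1,z_2,z_3,z_4)\in S^4$ with $z_1-z_2+z_3-z_4=0$. In both statements
$S$ is a finite nonempty subset of an Abelian group, $J\ge2$, and the implied
constants are absolute.

\begin{statement}{Balog--Szemer\'edi--Gowers theorem \cite{Gow98,TV06}}
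If $S$ has at least $|S|^3/J$ additive quadruples, then it has a subset $S'$
with $|S'|\ge J^{-O(1)}|S|$ and $|S'+S'|\le J^{O(1)}|S'|$.
\end{statement}

\begin{statement}{Polynomial Freiman--Ruzsa theorem \cite[Theorem~1.1]{GGMT24}}
Suppose that $sz=0$ for every element $z$ of the group, where $s\ge2$. If
$|S+S|\le J|S|$, then $S$ is covered by at most $(2J)^{O(s^3)}$ cosets of a
subgroup of size at most~$|S|$.
\end{statement}

Let $\hat U$ be the group of additive maps $U\to\RZ$, and let
$Z=U\times\hat U$. Note that $32Z=0$. Give the complex functions on $U$ the
inner product $\langle g,g'\rangle=\E_u\overline{g(u)}g'(u)$. For
$z=(h,\xi)\in Z$, define the unitary operator $W_z$ by
\[
(W_zg)(u)=e\big(-\xi(u)\big)\,g(u+h).
\]
If $z'=(h',\xi')$, then $W_zW_{z'}=e(-\xi'(h))\,W_{z+z'}$. Hence
\[
W_zW_{z'}=e\big([z,z']\big)\,W_{z'}W_z,
\qquad\text{where }[z,z']=\xi(h')-\xi'(h).
\]
A subgroup of $Z$ is {\em isotropic\/} if the alternating form $[\cdot,\cdot]$
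is zero on it. The trace of $W_z$ is $|U|$ for $z=0$, and zero otherwise.

Let $g$ be bounded by $1$, and put $p_g(z)=|\langle g,W_zg\rangle|^2$. The
number $\langle g,W_{(h,\xi)}g\rangle$ is the Fourier coefficient at $\xi$ of
the function $\Delta_hg(u)=g(u+h)\overline{g(u)}$. By Parseval's identity,
\begin{equation}\label{eq:parseval}
\sum_{\xi\in\hat U}p_g(h,\xi)\le1\qquad\text{for every }h\in U.
\end{equation}

\begin{statement}{Lemma 3}
If $p_g\ge\eta$ on a set $S\subseteq Z$, then $S$ has at least
$\eta^2|S|^4/|U|$ additive quadruples.
\end{statement}

To see this, choose numbers $c_z$ of absolute value $1$ with
$c_z\langle g,W_zg\rangle\ge\sqrt\eta$, and let $Y=\sum_{z\in S}c_zW_z$. Since
$\|g\|\le1$, the operator norm of $Y$ is at least $\sqrt\eta\,|S|$, and so
$\Tr(YY^*YY^*)\ge\eta^2|S|^4$. When we expand this trace, each additive
quadruple contributes a term of absolute value $|U|$, and all other terms are
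zero.

\begin{statement}{Lemma 4}
Let $H$ be a subgroup of $Z$, and let $H_0$ be maximal among the isotropic
subgroups of~$H$. Then $\sum_{z\in z_0+H}p_g(z)\le|H_0|$ for every $z_0\in Z$.
\end{statement}

The operators $W_w$ with $w\in H_0$ commute, so they have a common eigenvector.
Divide each of them by its eigenvalue on this vector. The resulting operators
$\tilde W_w$ form a unitary representation of~$H_0$. Decompose
$g=\sum_\chi g_\chi$ orthogonally, where $\chi$ ranges over the additive maps
$H_0\to\RZ$ and $\tilde W_wg_\chi=e(\chi(w))g_\chi$. For $z\in Z$, define
$\chi_z$ by $\chi_z(w)=[w,z]$. The commutation relation shows that $W_z$ maps
the eigenspace of $\chi$ into that of $\chi+\chi_z$. Therefore
\[
\langle g,W_z\tilde W_wg\rangle
=\sum_\chi e\big(\chi(w)\big)\,\langle g_{\chi+\chi_z},W_zg_\chi\rangle .
\]
Up to a phase, $W_z\tilde W_w$ is $W_{z+w}$. Parseval's identity on $H_0$ thus
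gives
\[
\sum_{w\in H_0}p_g(z+w)
=|H_0|\sum_\chi\big|\langle g_{\chi+\chi_z},W_zg_\chi\rangle\big|^2
\le|H_0|\sum_\chi\|g_\chi\|^2\,\|g_{\chi+\chi_z}\|^2 .
\]
If $z,z'\in z_0+H$ and $\chi_z=\chi_{z'}$, then $z-z'$ and $H_0$ generate an
isotropic subgroup of $H$, so $z-z'\in H_0$ by maximality. Different cosets of
$H_0$ in $z_0+H$ hence have different~$\chi_z$. Summing the last display over
these cosets gives at most $|H_0|\,\|g\|^4\le|H_0|$, which proves Lemma~4.

Now assume Eq.~\ref{eq:corr}, and write $p_i$ for $p_{g_i}$. The
Cauchy--Schwarz inequality in $y$ removes $g_2$ and leaves
\[
\delta^2\le\E_h\ \E_{x,y}\ e\big(b(h,y)\big)\,
\Delta_hg_1(x)\,\Delta_hg_3(x+y)\,\Delta_hg_4(x+Ty).
\]
Expand the three derivatives in Fourier series, with frequencies $\xi_1$,
$\xi_3$, and~$\xi$. The average over $x$ forces $\xi_1+\xi_3+\xi=0$, and the
average over $y$ forces $\xi_3+\xi\circ T+b(h,\cdot)=0$. With $z=(h,\xi)$, this
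means that $(h,\xi_3)=\Theta z$ and $(h,\xi_1)=\Theta'z$, where
\[
\Theta(h,\xi)=\big(h,\ -\xi\circ T-b(h,\cdot)\big),\qquad
\Theta'(h,\xi)=\big(h,\ \xi\circ(T-1)+b(h,\cdot)\big).
\]
Both maps are automorphisms of $Z$, because $T$ and $T-1$ are automorphisms
of~$U$. We obtain
\[
\delta^2|U|\le\sum_{z\in Z}\sqrt{p_1(\Theta'z)\,p_3(\Theta z)\,p_4(z)} .
\]
By Eq.~\ref{eq:parseval}, each $p_i$ sums to at most $|U|$ over~$Z$. A second
use of the Cauchy--Schwarz inequality therefore gives
\begin{equation}\label{eq:overlap}
\sum_{z\in Z}p_3(\Theta z)\,p_4(z)\ge\delta^4|U| .
\end{equation}

Put $\eta=\delta^4/3$ and
\[
S=\{z\in Z\ :\ p_4(z)\ge\eta\ \text{ and }\ p_3(\Theta z)\ge\eta\}.
\]
The points outside $S$ contribute at most $2\eta|U|$ to Eq.~\ref{eq:overlap},
and every term is at most $1$, so $|S|\ge\eta|U|$. By Eq.~\ref{eq:parseval}, at
most $1/\eta$ points of $S$ have any given first coordinate, so
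$|S|\le|U|/\eta$.

By Lemma~3, the set $S$ has at least $\eta^3|S|^3$ additive quadruples. Apply
the Balog--Szemer\'edi--Gowers theorem to $S$, and then the polynomial
Freiman--Ruzsa theorem, with $s=32$, to the resulting subset. We find a
subgroup $H\subseteq Z$ with $|H|\le|U|/\eta$, one coset of which contains at
least $\kappa_0|U|$ points of $S$, where $\kappa_0=\eta^{O(1)}$.

We now shrink $H$ twice. Lemma~4, applied to $g_4$ and this coset, gives an
isotropic subgroup $H_0\subseteq H$ with $|H_0|\ge\eta\kappa_0|U|$. Its index in
$H$ is at most $1/(\eta^2\kappa_0)$. Some coset $z_1+H_0$ thus contains at least
$\kappa_1|U|$ points of $S$, where $\kappa_1=\eta^2\kappa_0^2$. Next apply
Lemma~4 to $g_3$ and the coset $\Theta z_1+\Theta H_0$. This gives a subgroup
$H_1\subseteq H_0$ such that $\Theta H_1$ is isotropic and
$|H_1|\ge\eta\kappa_1|U|$. As before, some coset of $H_1$ contains at least
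$\kappa_2|U|$ points of $S$, where $\kappa_2=\eta^2\kappa_1^2$.

Let $U'$ be the projection of $H_1$ onto the first coordinate. The points just
found have at least $\eta\kappa_2|U|$ different first coordinates, all in one
coset of~$U'$. The index of $U'$ is therefore at most
$1/(\eta\kappa_2)=\eta^{-O(1)}$. As $\eta\ge\delta^6$, this is at most
$\delta^{-K}$ for an absolute constant~$K$.

For $u,v\in U'$, choose $(u,\xi)$ and $(v,\zeta)$ in $H_1$, and set
$\sigma(u,v)=\xi(v)$. Since $H_1$ is isotropic, $\xi(v)=\zeta(u)$. This shows
that $\sigma$ does not depend on the choices made, and that it is a symmetric
form on~$U'$. Since $\Theta H_1$ is isotropic too,
\[
\xi(Tv)+b(u,v)=\zeta(Tu)+b(v,u).
\]
If $Tu,Tv\in U'$, then $\xi(Tv)=\sigma(u,Tv)$ and $\zeta(Tu)=\sigma(v,Tu)$. This
is Eq.~\ref{eq:sym}, and Lemma~2 is proved.


\end{document}
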